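\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\left\langle #1 \right\rangle}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Id}{\mathrm{Id}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title{Column randomization and unitary designs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An $N\times N$ unitary matrix $W$ is $\gamma$-regular of order $t$ if its $t\times t$ submatrices have norm at most $N^{-\gamma}$ and the matrix $(|W_{ab}|^2-1/N)$ has norm at most $N^{-\gamma}$. Let $U_r=D_rWD_{r-1}\cdots WD_0$, where the $D_i$ are independent diagonal matrices of random phases. We show that for large $N$, a number of rounds $r$ that depends only on $\gamma$ suffices to ensure that
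$$
\Bigl|\E F(U_r)-\int F\Bigr|\leq \frac1N\int|F|
$$
for every polynomial $F$ of degree at most $2t$ in the entries and their conjugates; the integrals are with respect to the Haar measure. For the Walsh--Hadamard matrix this covers $t\leq N^{1/2-\gamma}$, and the exponent $1/2$ is optimal. As a consequence we prove the conjecture of Ji, Liu and Song that a constant number of Hadamard transforms and pseudorandom phases form a pseudorandom unitary, even when queries to the inverse, the transpose and the conjugate are allowed.
\end{abstract}

\section{Introduction}
A Haar distributed unitary matrix is the standard model of a generic change of basis, but it is expensive to sample and to apply. A popular substitute alternates a fixed fast transform with random diagonal matrices. Let $W$ be an $N\times N$ unitary matrix, let $D_0,D_1,\dots$ be independent diagonal matrices whose diagonal entries are independent and uniform on the unit circle, and set
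$$
U_r=D_rWD_{r-1}\cdots D_1WD_0 .
$$
The main example is the Walsh--Hadamard matrix $H=(N^{-1/2}(-1)^{\inr{a,b}})_{a,b\in\{0,1\}^n}$, where $N=2^n$. How many rounds are needed before $U_r$ cannot be told apart from a Haar unitary?

Much is known about such products (usually with real signs) when the test concerns individual vectors, a subspace, or dimension reduction; see, for example, \cite{AL,SX,Yang,ZM}. Here we consider all tests of a given degree at once. By a \emph{polynomial} on the unitary group we mean a polynomial in the entries of the matrix and in their complex conjugates, and $\int$ denotes integration with respect to the Haar probability measure.

\begin{Definition}\label{def:design}
A random unitary matrix $U$ is an $(\eps,t)$-design if every polynomial $F$ of degree at most $2t$ satisfies
$$
\Bigl|\E F(U)-\int F\Bigr|\leq\eps\int|F| .
$$
\end{Definition}

This is a demanding notion. Applied to squares of homogeneous polynomials, it implies that $U$ is a $t$-design with \emph{relative error} $\eps$ in the sense of \cite{BHH}. Moreover, consider a quantum algorithm that makes $t$ adaptive queries to $U$, $U^*$, $U^\top$, $\overline U$ or their controlled versions. Its amplitudes are polynomials of degree at most $t$, so the probability of any outcome is a nonnegative polynomial of degree at most $2t$ (this is the polynomial method of \cite{BBCMW}). Hence an $(\eps,t)$-design reproduces the probability of each outcome, however unlikely, up to a factor of $1\pm\eps$.

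\vskip0.3cm
Ji, Liu and Song \cite{JLS} called a keyed family of efficiently implementable unitaries on $n$ qubits \emph{pseudorandom} if no polynomial time quantum algorithm with oracle access distinguishes a random member of the family from a Haar unitary with non-negligible advantage. They proposed the following candidate. Let $f_\kappa:\{0,1\}^n\to\mathbb{Z}_N$ be a quantum-secure pseudorandom function with key $\kappa$, and put $T_\kappa={\rm diag}(\exp(2\pi i f_\kappa(a)/N))_a$.

\begin{Conjecture}\cite{JLS}\label{conj:JLS}
The product of a constant number of matrices $T_\kappa H$ with independent keys is a pseudorandom unitary.
\end{Conjecture}

The closest result on these products is due to Nakata, Hirche, Koashi and Winter \cite{NHKW}. They showed that when $t!$ is at most a small power of $N$, a number of rounds that is linear in $t$ yields an approximate $t$-design. Pseudorandom unitaries have since been obtained from other constructions, based on random permutations or Feistel networks: against non-adaptive queries in \cite{MPSY,CBBDHX}, against adaptive and inverse queries by Ma and Huang \cite{MH}, and with transposes and conjugates in \cite{SMLBH}. These security proofs control the additive error. The constructions of designs with relative error in \cite{BHH,CHHLMT,SHH,CSBH} have a depth that grows at least linearly with $t$. To the best of our knowledge, Conjecture \ref{conj:JLS} has remained open.

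\vskip0.3cm
Our approach comes from dimension reduction. Krahmer and Ward \cite{KW} discovered that a matrix that acts well on sparse vectors acts well on any small set once its columns are multiplied by random signs. That was extended to arbitrary sets in \cite{ORS}, and Mendelson obtained the gaussian probability estimate. Below, $\ell_*(T)$ is the gaussian mean-width of $T$, $d_T$ is its Euclidean radius, and $c,C$ are absolute constants.

\begin{Theorem}\cite{Men}\label{thm:Men}
Let $\delta\leq1/\sqrt{\log N}$ and assume that $A:\R^N\to\R^m$ satisfies $|\|Ax\|_2^2-1|\leq\delta\sqrt k$ for all $k$-sparse unit vectors $x$ and all $k\leq1/\delta^2$. If $T\subset\R^N$ and $D$ is a diagonal matrix of independent random signs, then
$$
\sup_{x\in T}\bigl|\|ADx\|_2^2-\|x\|_2^2\bigr|\leq C\bigl(d_T\delta\ell_*(T)+(\delta\ell_*(T))^2\bigr)
$$
with probability at least $1-2\exp(-c(\ell_*(T)/d_T)^2)$.
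\end{Theorem}

In the proof of Theorem \ref{thm:Men}, random selectors split the coordinates into two groups, one group is frozen, and regularity is invoked, scale by scale, only for inner products between sparse vectors. We show that the same mechanism works on tensor powers, where it produces a design. The appropriate notion of regularity is as follows. Let $E_S$ be the coordinate projection onto $\C^S$ and let $\|\ \|$ denote the operator norm.

\begin{Definition}\label{def:regular}
For a unitary matrix $W$ set
$$
\eta_t=\max_{|S|,|T|\leq t}\|E_SWE_T\|\qquad{\rm and}\qquad
\beta=\bigl\|\bigl(|W_{ab}|^2-1/N\bigr)_{a,b}\bigr\| .
$$
The matrix $W$ is $\gamma$-regular of order $t$ if $\max\{\eta_t,\beta\}\leq N^{-\gamma}$. It is flat if $|W_{ab}|=N^{-1/2}$ for every $a,b$.
\end{Definition}

Since $\|x+Wy\|_2^2-\|x\|_2^2-\|y\|_2^2=2{\rm Re}\inr{x,Wy}$, the parameter $\eta_t$ is at most the restricted isometry constant of order $2t$ of the $N\times2N$ matrix $(\Id,W)$. The parameter $\beta$ rules out examples such as block diagonal matrices. A flat matrix has $\eta_t\leq t/\sqrt N$ and $\beta=0$.

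\begin{Theorem}\label{thm:main}
The following is true for suitable absolute constants $c$ and $C$. Let $0<\gamma<1$, let $N\geq N_0(\gamma)$, and assume that $W$ is $\gamma$-regular of order $t$. If $r\geq C\gamma^{-3}$, then $U_r$ is an $(\eps,t)$-design for $\eps=N^{-c\gamma^3r}$.
\end{Theorem}

The point is that the number of rounds depends neither on $N$ nor on $t$. For flat matrices the estimate can be made sharper and explicit.

\begin{Theorem}\label{thm:flat}
Let $W$ be flat and set
$$
\eps=N^4\Bigl(\frac{6t}{\sqrt N}\Bigr)^{r/2}.
$$
If $\eps\leq1/2$, then $U_r$ is an $(\eps,t)$-design. In particular, if $t\leq N^{1/2-\gamma}/6$ and $r\geq10/\gamma$, then $U_r$ is a $(1/N,t)$-design.
\end{Theorem}

\begin{Corollary}\label{cor:JLS}
Conjecture \ref{conj:JLS} is true. The family $T_{\kappa_{17}}HT_{\kappa_{16}}\cdots HT_{\kappa_0}$ is pseudorandom, even against algorithms that may query the inverse, the transpose, the conjugate and their controlled versions.
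\end{Corollary}

We have not tried to minimize the number $17$.

\vskip0.3cm
For $W=H$, no bounded number of rounds reaches $t=\sqrt N$; see Lemma \ref{lemma:sharp}. The obstacle is that $H$ fixes a $\sqrt N$-sparse vector. Theorem \ref{thm:main} shows that with a more regular matrix one can go almost up to $t=N$, which by the same lemma is out of reach for every $W$.

\begin{Example}\label{ex:HDH}
Let $W=H\,{\rm diag}(\xi)H$, where $\xi$ is a vector of independent random signs. The main lemma of Rudelson and Vershynin \cite{RV} states that for $x_1,\dots,x_N\in\{-1,1\}^N$,
$$
\E\max_{|T|\leq s}\Bigl\|\sum_i\xi_iE_Tx_ix_i^\top E_T\Bigr\|\leq C\sqrt s\,(\log^2N)\max_{|T|\leq s}\Bigl\|\sum_iE_Tx_ix_i^\top E_T\Bigr\|^{1/2}.
$$
Applied to the rows of $\sqrt NH$ it gives $\E\eta_t\leq C'\sqrt{t/N}\log^2N$. The matrix $(|W_{ab}|^2)$ is a convolution on $\mathbb{Z}_2^n$ whose nontrivial eigenvalues are $N^{-1}\sum_a\xi_a\xi_{a+b}$, $b\neq0$. Thus $\E\beta\leq C'\sqrt{(\log N)/N}$ by Hoeffding's inequality. It follows that for $0<\gamma<1/3$ and large $N$, most choices of $\xi$ make $W$ $\gamma$-regular of order $N^{1-3\gamma}$. Once such a $\xi$ is fixed, a bounded number of rounds gives a design of that order, which can be applied to a vector in $O_\gamma(N\log N)$ operations.
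\end{Example}

Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Section \ref{sec:appl} contains the proofs of Theorem \ref{thm:flat} and Corollary \ref{cor:JLS}, and a construction of designs with relative error in depth that is logarithmic in $t$.

Earlier arguments for designs typically estimate a single spectral gap, valid for all the representations of degree at most $2t$, and then pay for the dimension $N^{O(t)}$ with order $t$ repetitions. Instead, in the spirit of the multi-scale conditions in \cite{ORS,Men}, we prove a separate estimate at every scale $k$: one round contracts the representations that first appear in degree $2k$ by $N^{-c(\gamma)k}$. Their dimension is at most $N^{2k}$, so a bounded number of rounds is enough. That last step is the Fourier method of Diaconis and Shahshahani \cite{DS}, and the only representation theory we need is the Peter--Weyl theorem.

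\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Write $[k]=\{1,\dots,k\}$, let $S_k$ be the symmetric group, and denote the Euclidean norm of a tensor by $\|\ \|_2$.

The unitary group acts on $\mathcal H_{p,q}=(\C^N)^{\otimes p}\otimes(\C^N)^{\otimes q}$ by $\rho(U)=U^{\otimes p}\otimes\overline U^{\otimes q}$. We call the first $p$ factors \emph{left positions} and the other $q$ factors \emph{right positions}. For a left position $i$ and a right position $j$, let $\Pi_{ij}$ be the orthogonal projection onto the vector $N^{-1/2}\sum_ae_a\otimes e_a$ in these two positions, tensored with the identity on the remaining ones. That vector is fixed by $U\otimes\overline U$, and therefore $\Pi_{ij}$ commutes with $\rho$. The \emph{traceless tensors} form the invariant subspace
$$
V_{p,q}=\bigcap_{i,j}\ker\Pi_{ij}.
$$

On $\mathcal H_{k,k}$ consider the orthogonal projections
$$
P=\E\rho(D_0)\qquad{\rm and}\qquad Q=\rho(W)^*P\rho(W).
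$$
The range of $P$ is spanned by the basis vectors $e_a\otimes e_b$, $a,b\in[N]^k$, for which $b$ is a rearrangement of $a$. Set
$$
\alpha_k=\sup\bigl\{|\inr{v,u}|:\ u\in V_{k,k}\cap\ran P,\ \ v\in V_{k,k}\cap\ran Q,\ \ \|u\|_2,\|v\|_2\leq1\bigr\},
$$
which is the norm of $P\rho(W)P$ on $V_{k,k}$.

\begin{Lemma}\label{lemma:Fourier}
For any unitary $W$ and $r\geq1$, $U_r$ is an $(\eps,t)$-design for $\eps=\sum_{k=1}^tN^{4k}\alpha_k^r$.
\end{Lemma}

\begin{proof}
The orthogonal complement of $V_{p,q}$ is the sum of the ranges of the $\Pi_{ij}$, and each of these ranges is isomorphic, as a representation, to $\mathcal H_{p-1,q-1}$. By induction, every irreducible constituent of $\mathcal H_{p,q}$ occurs in some $V_{p-s,q-s}$. Let $\Lambda$ be the set of nontrivial irreducible representations that occur in some $V_{p,q}$ with $p+q\leq2t$, and let $d_\lambda$ be the dimension of $\lambda$.

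A polynomial $F$ of degree at most $2t$ is a combination of matrix coefficients of the spaces $\mathcal H_{p,q}$, $p+q\leq2t$. Hence
$$
F(U)=\int F+\sum_{\lambda\in\Lambda}d_\lambda{\rm Tr}\bigl(\widehat F(\lambda)\lambda(U)\bigr),\qquad{\rm where}\quad\widehat F(\lambda)=\int F\lambda^* .
$$
As $\|\widehat F(\lambda)\|\leq\int|F|$,
$$
\Bigl|\E F(U_r)-\int F\Bigr|\leq\sum_{\lambda\in\Lambda}d_\lambda^2\,\|\E\lambda(U_r)\|\cdot\int|F| .
$$
If $\lambda$ occurs in $V_{p,q}$ and $p\neq q$, then $\E\lambda(U_r)=0$, because $D_0$ and $e^{i\theta}D_0$ have the same distribution. Otherwise $\lambda$ occurs in $V_{k,k}$ for some $1\leq k\leq t$. On $\mathcal H_{k,k}$ we have $\E\rho(U_r)=(P\rho(W)P)^r$, and so $\|\E\lambda(U_r)\|\leq\alpha_k^r$. Finally, the sum of $d_\lambda^2$ over the constituents of $V_{k,k}$ is at most $(\dim\mathcal H_{k,k})^2=N^{4k}$.
\end{proof}

It remains to estimate $\alpha_k$. Fix $k\leq t$ and $u,v$ as in the definition of $\alpha_k$. Let $P_{ij}$ be the projection onto the span of the vectors $e_a\otimes e_b$ with $a_i=b_j$, and let $Q_{ij}=\rho(W)^*P_{ij}\rho(W)$. Both act only on the left position $i$ and the right position $j$, and $\Pi_{ij}\leq P_{ij}$. For $\sigma\in S_k$ put
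$$
P_\sigma=\prod_{i=1}^kP_{i\sigma(i)}\qquad{\rm and}\qquad Q_\sigma=\prod_{i=1}^kQ_{i\sigma(i)} .
$$

Each basis vector in the range of $P$ belongs to the range of at least one $P_\sigma$; assign it to one such $\sigma$. Grouping the coordinates of $u$ and of $\rho(W)v$ accordingly, we obtain \emph{orthogonal} decompositions
$$
u=\sum_{\sigma\in S_k}u_\sigma,\quad u_\sigma\in\ran P_\sigma,\qquad{\rm and}\qquad v=\sum_{\tau\in S_k}v_\tau,\quad v_\tau\in\ran Q_\tau .
$$
The pieces need not be traceless, so we centre them. Set
$$
\tilde u_\sigma=\prod_{i=1}^k(\Id-\Pi_{i\sigma(i)})u_\sigma=\prod_{i=1}^k(P_{i\sigma(i)}-\Pi_{i\sigma(i)})u_\sigma ,
$$
and note that $\tilde u_\sigma\in\ran P_\sigma$ and $\|\tilde u_\sigma\|_2\leq\|u_\sigma\|_2$. Because $v$ is traceless, $\inr{v,\tilde u_\sigma}=\inr{v,u_\sigma}$. Therefore
\begin{equation}\label{eq:expand}
\inr{v,u}=\sum_{\sigma,\tau\in S_k}\inr{v_\tau,\tilde u_\sigma}=\Phi+\Psi,
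\end{equation}
where $\Phi$ is the sum over the pairs $(\sigma,\tau)$ that differ at more than $\gamma k/4$ points, and $\Psi$ is the sum over the other pairs. We control $\Phi$ using $\eta_t$ and $\Psi$ using $\beta$.

\subsection{Preliminary estimates}
The first observation is that each point at which $\sigma$ and $\tau$ agree contributes a factor of $\beta$.

\begin{Lemma}\label{lemma:agree}
If $\sigma$ and $\tau$ agree at $s\geq1$ points, then $|\inr{v_\tau,\tilde u_\sigma}|\leq\beta^s\|v_\tau\|_2\|u_\sigma\|_2$.
\end{Lemma}

\begin{proof}
On the two positions involved, the range of $P_{ij}-\Pi_{ij}$ consists of the vectors $\sum_ac_ae_a\otimes e_a$ with $\sum_ac_a=0$. After $W\otimes\overline W$ is applied to such a vector, the coefficient of $e_x\otimes e_x$ is
$$
\sum_a|W_{xa}|^2c_a=\sum_a\bigl(|W_{xa}|^2-1/N\bigr)c_a .
$$
Thus $\|Q_{ij}(P_{ij}-\Pi_{ij})\|\leq\beta$. If $\sigma(i)=\tau(i)=j$, then $v_\tau$ is fixed by $Q_{ij}$ and $\tilde u_\sigma$ is fixed by $P_{ij}-\Pi_{ij}$. Different points $i$ give disjoint pairs of positions, so the norms multiply.
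\end{proof}

Centring destroys orthogonality. The next lemma shows that the loss is only exponential in $k$, although there are $k!$ pieces.

\begin{Lemma}\label{lemma:uncond}
If $k\leq N$ and $|c_\sigma|\leq1$ for every $\sigma$, then $\|\sum_\sigma c_\sigma\tilde u_\sigma\|_2\leq4^k$.
\end{Lemma}

\begin{proof}
A direct computation gives $\Pi_{ij}\Pi_{ij'}\Pi_{ij}=N^{-2}\Pi_{ij}$ for $j\neq j'$, that is, $\|\Pi_{ij}\Pi_{ij'}\|=1/N$. The norm of $\sum_j\Pi_{ij}$ equals that of the block matrix $(\Pi_{ij}\Pi_{ij'})_{j,j'}$, and so it is at most $1+(k-1)/N\leq2$.

For $I\subset[k]$ and an injection $\nu:I\to[k]$ let $\Pi_\nu=\prod_{i\in I}\Pi_{i\nu(i)}$. If $I=I'\cup\{i\}$ and $i\notin I'$, then
$$
\sum_{\nu:I\to[k]}\Pi_\nu=\sum_{\nu':I'\to[k]}\Pi_{\nu'}\sum_{j\notin\nu'(I')}\Pi_{ij}\leq2\sum_{\nu':I'\to[k]}\Pi_{\nu'},
$$
since $\Pi_{\nu'}$ and the inner sum act on disjoint positions. By induction $\|\sum_\nu\Pi_\nu\|\leq2^{|I|}$. Now expand the product that defines $\tilde u_\sigma$:
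$$
\sum_\sigma c_\sigma\tilde u_\sigma=\sum_{I\subset[k]}(-1)^{|I|}\sum_{\nu:I\to[k]}\Pi_\nu z_\nu,\qquad{\rm where}\quad z_\nu=\sum_{\sigma|_I=\nu}c_\sigma u_\sigma .
$$
For a fixed $I$, orthogonality gives $\sum_\nu\|z_\nu\|_2^2\leq1$, and by the Cauchy--Schwarz inequality $\|\sum_\nu\Pi_\nu z_\nu\|_2\leq\|\sum_\nu\Pi_\nu\|^{1/2}\leq2^{k/2}$. The claim follows by summing over $I$.
\end{proof}

\subsection{A decoupling argument}
Sparsity enters through the following observation. Suppose that the partners of a left position under $\sigma$ and under $\tau$ lie in two disjoint groups of right positions. One group may then be frozen in the standard basis and the other in the basis defined by $W$. That confines the left position to a sparse set in each of the two bases. A similar norm estimate is used in the study of monogamy-of-entanglement games \cite{TFKW}.

\begin{Lemma}\label{lemma:decouple}
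Let $I,J\subset[k]$. Assume that $u'$ belongs to the span of the ranges of the $P_\sigma$ with $\sigma(I)\subset J$, and that $v'$ belongs to the span of the ranges of the $Q_\tau$ with $\tau(I)\subset J^c$. Then
$$
|\inr{v',u'}|\leq\eta_t^{|I|}\|u'\|_2\|v'\|_2 .
$$
\end{Lemma}

\begin{proof}
For a tuple $b$ let $S(b)\subset[N]$ be the set of its entries. Every basis vector $e_a\otimes e_b$ in the support of $u'$ satisfies $a_i\in S(b|_J)$ for all $i\in I$. Hence $u'$ is fixed by the orthogonal projection
$$
R=\sum_{b\in[N]^J}(E_{S(b)})^{\otimes I}\otimes G_b .
$$
Here the first factor acts on the left positions in $I$, $G_b$ is the projection onto $e_b$ in the right positions in $J$, and identities are omitted. In the same way, $v'$ is fixed by
$$
R'=\sum_{y\in[N]^{J^c}}(W^*E_{S(y)}W)^{\otimes I}\otimes G'_y ,
$$
where the $G'_y$ are mutually orthogonal projections acting on the right positions in $J^c$. Since $J$ and $J^c$ are disjoint, the operators $G_b\otimes G'_y$ are mutually orthogonal projections, and
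$$
R'R=\sum_{b,y}(W^*E_{S(y)}WE_{S(b)})^{\otimes I}\otimes G_b\otimes G'_y
$$
is block diagonal. The sets $S(b)$ and $S(y)$ have at most $k\leq t$ elements, so every block has norm at most $\eta_t^{|I|}$.
\end{proof}

\subsection{Estimating $\Phi$}
From here on $W$ is $\gamma$-regular of order $t$. In particular $\eta_t<1$, and so $k\leq t<N$.

Applying Lemma \ref{lemma:decouple} to each pair $(\sigma,\tau)$ separately would cost a power of $k!$, which is too much. Instead we group the pairs into few classes, each of which admits a single choice of $I$ and $J$.

\begin{Theorem}\label{thm:Phi}
We have $|\Phi|\leq(576/\gamma)^kN^{-\gamma^3k/544}$.
\end{Theorem}

\begin{proof}
Set $L=\lceil16/\gamma\rceil\leq17/\gamma$ and $K=\lceil k^{1/L}\rceil\leq2N^{\gamma/16}$. Label the right positions by distinct words $w(j)=(w_1(j),\dots,w_L(j))\in[K]^L$. The \emph{type} of a pair $(\sigma,\tau)$ is the function $\theta:[k]\to\{0,\dots,L\}$ defined as follows: $\theta(i)=0$ if $\sigma(i)=\tau(i)$, and otherwise $\theta(i)$ is the first index at which the words $w(\sigma(i))$ and $w(\tau(i))$ differ. There are at most $(L+1)^k\leq(18/\gamma)^k$ types, and $\Phi$ is the sum over the pairs whose type is nonzero at more than $\gamma k/4$ points.

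Fix such a type $\theta$. There is some $h\in[L]$ for which $I_0=\theta^{-1}(h)$ has cardinality
$$
s\geq\frac{\gamma k}{4L}\geq\frac{\gamma^2k}{68}.
$$
Next, fix $g,g'\in[K]^{I_0}$ such that $g_i\neq g_i'$ for every $i\in I_0$, and let
$$
\mathcal S=\{\sigma:w_h(\sigma(i))=g_i\ {\rm for\ all}\ i\in I_0\},\qquad
\mathcal T=\{\tau:w_h(\tau(i))=g'_i\ {\rm for\ all}\ i\in I_0\}.
$$
Each pair of type $\theta$ belongs to exactly one of the sets $\mathcal S\times\mathcal T$, and the number of these sets is at most $K^{2s}\leq4^kN^{\gamma s/8}$.

We choose $I$ and $J$ using selectors, as in \cite{Men}. Let $B$ be a random subset of $[K]$ that contains each letter independently with probability $1/2$. The set $I=\{i\in I_0:g_i\in B,\ g_i'\notin B\}$ has expected cardinality $s/4$, so we may fix $B$ for which $|I|\geq s/4$. If $J=\{j:w_h(j)\in B\}$, then $\sigma(I)\subset J$ for all $\sigma\in\mathcal S$ and $\tau(I)\subset J^c$ for all $\tau\in\mathcal T$. By Lemma \ref{lemma:decouple}, Lemma \ref{lemma:uncond} and the orthogonality of the $v_\tau$, for any signs $c_\sigma$ and $c'_\tau$,
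\begin{equation}\label{eq:rectangle}
\Bigl|\sum_{\sigma\in\mathcal S}\sum_{\tau\in\mathcal T}c_\sigma c'_\tau\inr{v_\tau,\tilde u_\sigma}\Bigr|\leq4^kN^{-\gamma s/4}.
\end{equation}

We still have to restrict the sum to pairs of type $\theta$. Let $\chi_{i,\ell}(\sigma,\tau)$ be the indicator of the event that $w(\sigma(i))$ and $w(\tau(i))$ have the same first $\ell$ letters. The indicator of the type $\theta$ is
$$
\prod_{\theta(i)=0}\chi_{i,L}\prod_{\theta(i)\neq0}\bigl(\chi_{i,\theta(i)-1}-\chi_{i,\theta(i)}\bigr).
$$
Expanded, this is a signed sum of at most $2^k$ indicators of events of the form $\{f(\sigma)=f(\tau)\}$, where $f$ is a function on $S_k$ that records a list of prefixes. Each of these indicators equals $\E\,\xi_{f(\sigma)}\xi_{f(\tau)}$ for independent random signs $\xi$ indexed by the range of $f$. Thus, by \eqref{eq:rectangle}, the sum of $\inr{v_\tau,\tilde u_\sigma}$ over the pairs of type $\theta$ in $\mathcal S\times\mathcal T$ has modulus at most $8^kN^{-\gamma s/4}$.

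Summing over $g$ and $g'$, the contribution of the type $\theta$ is at most
$$
32^kN^{-\gamma s/8}\leq32^kN^{-\gamma^3k/544},
$$
and it remains to sum over the types.
\end{proof}

\subsection{Estimating $\Psi$}
\begin{Lemma}\label{lemma:Psi}
We have $|\Psi|\leq2^kN^{-\gamma k/2}$.
\end{Lemma}

\begin{proof}
Write $\tau=\sigma\pi$. In the sum that defines $\Psi$, the permutation $\pi$ moves at most $\gamma k/4$ points, and there are at most $2^kk^{\gamma k/4}\leq2^kN^{\gamma k/4}$ such permutations. Each of them has at least $3k/4$ fixed points. By Lemma \ref{lemma:agree} and the Cauchy--Schwarz inequality,
$$
\sum_\sigma|\inr{v_{\sigma\pi},\tilde u_\sigma}|\leq N^{-3\gamma k/4}\sum_\sigma\|v_{\sigma\pi}\|_2\|u_\sigma\|_2\leq N^{-3\gamma k/4},
$$
and the claim follows by summing over $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:expand}, Theorem \ref{thm:Phi} and Lemma \ref{lemma:Psi}, for every $k\leq t$,
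$$
\alpha_k\leq\bigl(600\gamma^{-1}N^{-\gamma^3/544}\bigr)^k\leq N^{-\gamma^3k/1088},
$$
provided that $N\geq N_0(\gamma)$. Set $x=\gamma^3r/1088$. If $x\geq10$, then
$$
\sum_{k=1}^tN^{4k}\alpha_k^r\leq\sum_{k\geq1}N^{(4-x)k}\leq N^{5-x}\leq N^{-x/2},
$$
and Lemma \ref{lemma:Fourier} completes the proof.
\end{proof}

\section{Application - The Walsh--Hadamard matrix}\label{sec:appl}
When $W$ is flat, the terms in \eqref{eq:expand} are small enough to be summed one at a time. For $\pi\in S_k$ let $|\pi|$ be $k$ minus the number of cycles of $\pi$.

\begin{Lemma}\label{lemma:cycle}
If $W$ is flat, then $\|Q_\tau P_\sigma\|\leq N^{-|\sigma^{-1}\tau|/2}$.
\end{Lemma}

\begin{proof}
Let $\pi=\sigma^{-1}\tau$ and note that $\|Q_\tau P_\sigma\|=\|P_\tau\rho(W)P_\sigma\|$. Index the basis vectors in the ranges of $P_\sigma$ and $P_\tau$ by their left coordinates, $a\in[N]^k$ and $x\in[N]^k$ respectively. The entries of $P_\tau\rho(W)P_\sigma$ are then $\prod_iW_{x_ia_i}\overline W_{x_ia_{\pi(i)}}$. This matrix is a tensor product over the cycles of $\pi$, and a cycle of length $\ell$ contributes the matrix
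$$
M(x,a)=\overline W_{x_\ell a_1}\cdot M_0(x,a),\qquad{\rm where}\quad M_0(x,a)=\prod_{i=1}^\ell W_{x_ia_i}\prod_{i=1}^{\ell-1}\overline W_{x_ia_{i+1}} .
$$
The operator $M_0$ is a composition: apply $W$ to the first coordinate, multiply by $\overline W_{x_1a_2}$, apply $W$ to the second coordinate, multiply by $\overline W_{x_2a_3}$, and so on. Each of the $\ell-1$ multiplications is $N^{-1/2}$ times a unitary operator, and thus $\|M_0\|=N^{-(\ell-1)/2}$.

Finally, $\overline W_{x_\ell a_1}$ is the inner product of a unit vector that depends only on $x$ (a row of $\overline W$) with the unit vector $e_{a_1}$, which depends only on $a$. Entrywise multiplication by such a matrix does not increase the operator norm. Hence $\|M\|\leq N^{-(\ell-1)/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
The assumption $\eps\leq1/2$ implies that $t\leq\sqrt N/6$. Since $\beta=0$, Lemma \ref{lemma:agree} shows that a term in \eqref{eq:expand} vanishes whenever $\sigma^{-1}\tau$ has a fixed point. In particular, $\alpha_1=0$. A permutation without fixed points satisfies $|\pi|\geq k/2$, so by Lemma \ref{lemma:cycle} and the Cauchy--Schwarz inequality,
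$$
\alpha_k\leq\sum_{|\pi|\geq k/2}N^{-|\pi|/2}.
$$
The number of $\pi\in S_k$ with $|\pi|=j$ is the coefficient of $z^j$ in $\prod_{i<k}(1+iz)$. It is at most $(k^2/2)^j/j!$, which is at most $(ek)^j$ when $j\geq k/2$. Therefore, for $2\leq k\leq t$,
$$
\alpha_k\leq\sum_{j\geq k/2}\Bigl(\frac{ek}{\sqrt N}\Bigr)^j\leq2\Bigl(\frac{ek}{\sqrt N}\Bigr)^{k/2}\leq\Bigl(\frac{6t}{\sqrt N}\Bigr)^{k/2}.
$$
It follows that $\sum_{k=1}^tN^{4k}\alpha_k^r\leq\sum_{k\geq2}\eps^k\leq\eps$, and we conclude by Lemma \ref{lemma:Fourier}.
\end{proof}

If $F$ has degree at most $2t$, then $F(U_r)$ has degree at most $2t$ in the entries of each $D_i$ and their conjugates. Also, when $2t<N$, a uniformly distributed $N$-th root of unity has the same moments up to order $2t$ as a uniform point on the circle. This gives the following remark.

\begin{Remark}\label{rem:discrete}
Theorems \ref{thm:main} and \ref{thm:flat} remain true if $2t<N$, the matrices $D_i$ are independent, and the diagonal entries of each one are $2t$-wise independent, uniformly distributed $N$-th roots of unity.
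\end{Remark}

\begin{proof}[Proof of Corollary \ref{cor:JLS}]
Consider a polynomial time algorithm that makes $t={\rm poly}(n)$ queries of the allowed kinds. Each query can be simulated efficiently with a bounded number of quantum queries to the functions $f_{\kappa_0},\dots,f_{\kappa_{17}}$. Replacing these, one at a time, by independent uniformly random functions changes the acceptance probability by a negligible amount. By Theorem \ref{thm:flat} and Remark \ref{rem:discrete}, for large $n$ the resulting matrix is an $(\eps,t)$-design with
$$
\eps=(6t)^{17/2}\,2^{-n/4}.
$$
For a fixed oracle, the acceptance probability is a polynomial of degree at most $2t$ with values in $[0,1]$. Its expectation therefore differs from the Haar average by at most $\eps$, which is negligible.

The product of $18$ matrices $T_\kappa H$ is obtained by multiplying on the right by $H$, and that preserves the Haar measure. Thus Conjecture \ref{conj:JLS} holds as well.
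\end{proof}

Quantum-secure pseudorandom functions exist whenever quantum-secure one-way functions do \cite{Zha}. No computational assumption is needed if $t$ is known in advance.

\begin{Corollary}\label{cor:depth}
For $t\leq2^{n/4}/6$ there is an explicit $(2^{-n},t)$-design on $n$ qubits that uses $82tn$ random bits. It is implemented by a circuit of two-qubit gates of depth $O(\log(2t)\log(2n))$ with ${\rm poly}(n,t)$ ancillas.
\end{Corollary}

\begin{proof}
Take $W=H$ and $r=40$. Identify $\{0,1\}^n$ both with the field of $N$ elements and with $\mathbb{Z}_N$. Let the phases in each of the $41$ diagonal matrices be $\exp(2\pi if(a)/N)$, where $f$ is a random polynomial of degree less than $2t$ over that field. Theorem \ref{thm:flat} and Remark \ref{rem:discrete} then apply with $\gamma=1/4$. A multiplication in the field has depth $O(\log(2n))$, so trees of copies, products and sums compute $f(a)$ reversibly in depth $O(\log(2t)\log(2n))$. The phase is applied by $n$ one-qubit gates in parallel, after which the computation is undone.
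\end{proof}

A seed of length $O(tn)$ was previously achieved in \cite{OSP}, and depth logarithmic in $t$ was achieved in \cite{CSBH} for the additive distinguishing advantage. Corollary \ref{cor:depth} gives both with relative error.

\vskip0.3cm
We end by showing that the ranges of $t$ in Theorem \ref{thm:flat} and in Example \ref{ex:HDH} have the best possible exponents.

\begin{Lemma}\label{lemma:sharp}
Fix $r$ and let $N$ be sufficiently large.
\begin{enumerate}
\item[(1)] If $N$ is a power of $4$ and $W=H$, then $U_r$ is not a $(1/2,\sqrt N)$-design.
\item[(2)] For any unitary $W$, $U_r$ is not a $(1/2,N)$-design.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $t=\sqrt N$ and let $x$ be the normalized indicator of the self-dual subspace $S=\{(a,a):a\in\{0,1\}^{n/2}\}$. Then $|S|=t$ and $Hx=x$. With probability at least $(2\pi(r+1))^{-(r+1)t}$, all the phases indexed by $S$ are within $1/(2(r+1))$ of $1$. On that event $\|U_rx-x\|_2\leq1/2$. Hence $F(U)=|\inr{Ux,x}|^{2t}$ satisfies
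$$
\E F(U_r)\geq\bigl(4(2\pi(r+1))^{r+1}\bigr)^{-t},\qquad{\rm while}\qquad\int F=\binom{N+t-1}{t}^{-1}\leq N^{-t/2}.
$$

(2) The homogeneous polynomials of degree $N$ in the entries of $U$, without conjugates, form a space of functions on the unitary group of dimension $\binom{N^2+N-1}{N}\geq N^N$. For such a polynomial $f$, the function $f(U_r)$ is homogeneous of degree $N$ in each of the $r+1$ diagonals, so it belongs to a space of dimension $\binom{2N-1}{N}^{r+1}\leq4^{(r+1)N}$. If $N>4^{r+1}$, some nonzero $f$ satisfies $f(U_r)\equiv0$, and $F=|f|^2$ violates Definition \ref{def:design}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} N.~Ailon and E.~Liberty. Fast dimension reduction using Rademacher series on dual BCH codes. \emph{Discrete Comput. Geom.} 42, 2009.

\bibitem{BBCMW} R.~Beals, H.~Buhrman, R.~Cleve, M.~Mosca and R.~de Wolf. Quantum lower bounds by polynomials. \emph{J. ACM} 48, 2001.

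\bibitem{BHH} F.~Brand\~ao, A.~Harrow and M.~Horodecki. Local random quantum circuits are approximate polynomial-designs. \emph{Comm. Math. Phys.} 346, 2016.

\bibitem{CBBDHX} C.-F.~Chen, A.~Bouland, F.~Brand\~ao, J.~Docter, P.~Hayden and M.~Xu. Efficient unitary designs and pseudorandom unitaries from permutations. arXiv:2404.16751, 2024.

\bibitem{CHHLMT} C.-F.~Chen, J.~Haah, J.~Haferkamp, Y.~Liu, T.~Metger and X.~Tan. Incompressibility and spectral gaps of random circuits. arXiv:2406.07478, 2024.

\bibitem{CSBH} L.~Cui, T.~Schuster, F.~Brand\~ao and H.-Y.~Huang. Unitary designs in nearly optimal depth. arXiv:2507.06216, 2025.

\bibitem{DS} P.~Diaconis and M.~Shahshahani. Generating a random permutation with random transpositions. \emph{Z. Wahrsch. Verw. Gebiete} 57, 1981.

\bibitem{JLS} Z.~Ji, Y.-K.~Liu and F.~Song. Pseudorandom quantum states. In \emph{CRYPTO}, 2018.

\bibitem{KW} F.~Krahmer and R.~Ward. New and improved Johnson--Lindenstrauss embeddings via the restricted isometry property. \emph{SIAM J. Math. Anal.} 43, 2011.

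\bibitem{MH} F.~Ma and H.-Y.~Huang. How to construct random unitaries. In \emph{STOC}, 2025.

\bibitem{Men} S.~Mendelson. Column randomization and almost-isometric embeddings. arXiv preprint, March 2021.

\bibitem{MPSY} T.~Metger, A.~Poremba, M.~Sinha and H.~Yuen. Simple constructions of linear-depth $t$-designs and pseudorandom unitaries. In \emph{FOCS}, 2024.

\bibitem{NHKW} Y.~Nakata, C.~Hirche, M.~Koashi and A.~Winter. Efficient quantum pseudorandomness with nearly time-independent Hamiltonian dynamics. \emph{Phys. Rev. X} 7, 2017.

\bibitem{OSP} R.~O'Donnell, R.~Servedio and P.~Paredes. Explicit orthogonal and unitary designs. In \emph{FOCS}, 2023.

\bibitem{ORS} S.~Oymak, B.~Recht and M.~Soltanolkotabi. Isometric sketching of any set via the restricted isometry property. \emph{Inf. Inference} 7, 2018.

\bibitem{RV} M.~Rudelson and R.~Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. \emph{Comm. Pure Appl. Math.} 61, 2008.

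\bibitem{SHH} T.~Schuster, J.~Haferkamp and H.-Y.~Huang. Random unitaries in extremely low depth. \emph{Science} 389, 2025.

\bibitem{SMLBH} T.~Schuster, F.~Ma, A.~Lombardi, F.~Brand\~ao and H.-Y.~Huang. Strong random unitaries and fast scrambling. arXiv:2509.26310, 2025.

\bibitem{SX} M.~Sun and Z.~Xu. Hadamard transforms for dimension reduction. arXiv:2610.25762, 2026.

\bibitem{TFKW} M.~Tomamichel, S.~Fehr, J.~Kaniewski and S.~Wehner. A monogamy-of-entanglement game with applications to device-independent quantum cryptography. \emph{New J. Phys.} 15, 2013.

\bibitem{Yang} Y.~Yang. Subspace embeddings with the rerandomized SRHT. arXiv:2609.13946, 2026.

\bibitem{Zha} M.~Zhandry. How to construct quantum random functions. In \emph{FOCS}, 2012.

\bibitem{ZM} T.~Zilca and G.~Mendelson. Approximating uniform random rotations by two-stage structured Hadamard rotations in high dimensions. arXiv:2604.23418, 2026.
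\end{thebibliography}

\end{document}
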